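\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\E}{\mathrm{E}}
\newcommand{\PP}{\mathrm{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\an}{a_{\mathrm{near}}}
\newcommand{\af}{a_{\mathrm{far}}}
\newcommand{\Un}{U_{\mathrm{near}}}
\newcommand{\dd}{\mathfrak{d}}

\begin{document}

\title{Particle methods for McKean--Vlasov equations with Coulomb and Newton forces:\\ the three-dimensional mean-field limit without cut-off}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the mean-field limit for $N$ Langevin particles in three dimensions that start independently and interact through the exact Coulomb or Newton force. On every finite time interval, with high probability, they follow independent solutions of the limiting McKean--Vlasov equation with average pathwise error $N^{-1/2+\varepsilon}$. The exponent $1/2$ cannot be improved. This derives the Vlasov--Poisson--Fokker--Planck equation from point particles. The noise may also vanish like a small power of $N$, in which case the limit is the Vlasov--Poisson equation. The estimate is uniform over regularizations of the force, so it covers the projected particle method with no upper restriction on the number of Fourier modes. The proof combines a partial change of measure with a cluster expansion for close encounters.
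\end{abstract}

\noindent\emph{Keywords:} McKean--Vlasov equations, propagation of chaos, Vlasov--Poisson--Fokker--Planck equation, projected particle methods.\newline
\emph{2020 MSC:} 60K35, 60H10, 35Q83, 65C35.

\section{Introduction}

A McKean--Vlasov equation describes one member of a large population of weakly interacting particles \cite{McKean,Sznitman}. The original examples are the charges in a plasma and the stars in a galaxy. In both, the force obeys the inverse square law, and so both lie outside the classical theory of particle approximations, which requires Lipschitz coefficients.

Let $\D$ be $\R^3$ or the torus $\T^3=(\R/2\pi\mathbb{Z})^3$, let $T>0$, and let $W$ be a three-dimensional Brownian motion. We consider the equation for $\bar Z=(\bar X,\bar V)\in\D\times\R^3$ given by
\begin{equation}\label{eq:mv}
\left\{
\begin{array}{l}
d\bar X_t=\bar V_t\,dt,\qquad
d\bar V_t=\bigl(a*\rho_t(\bar X_t)-\beta\bar V_t\bigr)\,dt+\sigma_0\,dW_t,\\[2pt]
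\rho_t=\mathrm{Law}(\bar X_t),\qquad t\in[0,T].
\end{array}\right.
\end{equation}
Here $\beta,\sigma_0\ge0$, and $\bar Z_0$ has a density $f_0$. The main case is
\begin{equation}\label{eq:coulomb}
\D=\R^3,\qquad a(x)=\pm\frac{x}{4\pi|x|^3},
\end{equation}
with the upper sign for electrostatics and the lower sign for gravitation. The density $f_t$ of $\bar Z_t$ then solves the Vlasov--Poisson--Fokker--Planck equation
\begin{equation}\label{eq:vpfp}
\partial_tf+v\cdot\nabla_xf+(a*\rho_t)\cdot\nabla_vf=\beta\,\mathrm{div}_v(vf)+\tfrac12\sigma_0^2\Delta_vf .
\end{equation}
For $\beta=\sigma_0=0$ this is the Vlasov--Poisson equation.

The associated particle system for $Z^i=(X^i,V^i)$, $i=1,\dots,N$, is
\begin{equation}\label{eq:par}
dX^i_t=V^i_t\,dt,\qquad
dV^i_t=\Bigl(\frac1N\sum_{j\ne i}\tilde a(X^i_t-X^j_t)-\beta V^i_t\Bigr)dt+\sigma\,dW^i_t,
\end{equation}
where the pairs $(Z^i_0,W^i)$ are independent copies of $(\bar Z_0,W)$. In the physical system $\tilde a=a$ and $\sigma=\sigma_0$. In a numerical method $\tilde a$ is an approximation of $a$. The mean-field problem is to show that \eqref{eq:par} converges to \eqref{eq:mv} as $N\to\infty$.

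For Lipschitz kernels the pathwise error is of order $N^{-1/2}$ \cite{Sznitman}. Belomestny and Schoenmakers \cite{BS} proposed to project the kernel on finitely many basis functions, which makes the cost linear in $N$. They bounded the error by $N^{-1/2}$ plus a tail of the expansion, under summability conditions on its coefficients. Multilevel methods have since reduced the cost further, for kernels that are at least Lipschitz \cite{STT,HKN,BoSa}. The inverse square law satisfies none of these conditions.

For the force \eqref{eq:coulomb}, convergence itself is a long-standing question, and the known results are of two kinds. Those of the first kind remove the singularity below a length $N^{-\alpha}$. Without noise, Lazarovici and Pickl \cite{LP} treat $\alpha<1/3$, and Feistl-Held and Pickl \cite{FHP} treat $\alpha<5/12$. With noise, see Carrillo, Choi and Salem \cite{CCS} and Huang, Liu and Pickl \cite{HLP}. These lengths exceed $N^{-1/2}$, the distance of closest approach for a typical particle. The closest pair in the whole system comes within about $N^{-1}$.

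Results of the second kind have no cut-off. Hauray and Jabin \cite{HJ} treat forces of size $|x|^{-p}$ with $p<1$, and Hauray and Salem \cite{HS} treat the one-dimensional equation. The duality method of Bresch, Duerinckx and Jabin \cite{BDJ} covers locally square integrable forces, which in three dimensions means $p<3/2$. See also \cite{HZZ} for recent quantitative results on singular kinetic equations. Closest to our problem is the work of Bresch, Jabin and Soler \cite{BJS}. They derive the repulsive equation in two dimensions for short times, with a partial result in three dimensions, where their weighted condition on the initial law excludes independent particles.

In this paper we prove convergence for the force \eqref{eq:coulomb} itself, whenever $\sigma_0>0$. The result holds for both signs, for independent initial data and for all times, and the rate is optimal up to $N^\varepsilon$. It remains valid when $\sigma$ tends to zero no faster than $N^{-\kappa}$, $\kappa<1/20$, and then yields the Vlasov--Poisson equation as a limit of point particles. It also extends the error bound of \cite{BS}, in probability and with an arbitrarily small loss in the exponent, to projections of the Coulomb force. We know of no earlier proof of these statements. The noiseless particle system, $\sigma=0$, is not covered.

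Section~\ref{sec:method} describes the projected method. Section~\ref{sec:conv} states the main theorem and explains the idea of its proof. Section~\ref{sec:models} applies it to plasmas and gravitating systems. The proof occupies Section~\ref{sec:proofs}, and two auxiliary facts are verified in the Appendix.

\section{Projected particle method}\label{sec:method}

Fix a smooth even function $\chi:\R^3\to[0,1]$ that equals $1$ for $|x|\le1/2$ and $0$ for $|x|\ge1$. In this section $\D=\T^3$ and $a(x)=\sum_{k\in\mathbb{Z}^3}\hat a_ke^{\mathrm{i}k\cdot x}$ is odd. Put
\[
\alpha_k(x)=\hat a_ke^{\mathrm{i}k\cdot x},\qquad
\gamma_k(t)=\E\bigl[e^{-\mathrm{i}k\cdot\bar X_t}\bigr],\qquad
\gamma_k^N(t)=\frac1N\sum_{j=1}^Ne^{-\mathrm{i}k\cdot X^j_t}.
\]
The mean field has the expansion $a*\rho_t=\sum_k\gamma_k(t)\alpha_k$. The method of \cite{BS}, with a smooth truncation at frequency $K$, is
\begin{equation}\label{eq:proj}
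dX^i_t=V^i_t\,dt,\qquad
dV^i_t=\Bigl(\sum_k\chi(k/K)\,\gamma^N_k(t)\,\alpha_k(X^i_t)-\beta V^i_t\Bigr)dt+\sigma\,dW^i_t .
\end{equation}
Evaluating all the forces takes $O(NK^3)$ operations. The system \eqref{eq:proj} is \eqref{eq:par} with $\tilde a=a_K:=\sum_k\chi(k/K)\alpha_k$, because $a_K(0)=0$. We put $a_\infty=a$.

\begin{rem}
For the periodic Coulomb force $|\hat a_k|$ is proportional to $|k|^{-1}$. The Lipschitz constant of $a_K$ is then of order $K^3$, and Gronwall's lemma gives error constants that grow exponentially in a power of $K$. The constants below do not depend on $K$.
\end{rem}

\section{Convergence analysis}\label{sec:conv}

We write $|x|$ for the distance from $x\in\D$ to the origin, and $z=(x,v)$. We make the following assumptions, with a constant $L\ge1$.

\begin{description}
\item[(AK)] $a=-\nabla U$ and $\tilde a=-\nabla\tilde U$, where $U$ and $\tilde U$ are even, of class $C^2$ away from the origin, and
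\[
|\nabla^nU(x)|+|\nabla^n\tilde U(x)|\le L|x|^{-1-n},\qquad n=0,1,2.
\]
\item[(AI)] $f_0(z)\le Le^{-|z|/L}$, and $\beta,\sigma_0,\sigma\in[0,L]$.
\item[(AS)] Equation \eqref{eq:mv} has a solution on $[0,T]$ for which each $\rho_t$ has a density bounded by $L$.
\end{description}

No sign condition is imposed on the potentials. Under (AK) and (AS) the field $a*\rho_t$ is bounded and log-Lipschitz. Hence, with $\rho$ given, the first line of \eqref{eq:mv} has a unique solution for every initial point and every Brownian path. Let $\bar Z^i$ be the solution with data $(Z^i_0,W^i)$. The processes $\bar Z^i$ are independent copies of $\bar Z$, and $f_t\le Le^{3\beta T}$ by Liouville's theorem.

The system \eqref{eq:par} has a unique solution as long as the distances between the particles stay away from zero. Its existence up to time $T$ is part of the theorem. We define the consistency error
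\[
\dd=|\sigma-\sigma_0|+\sup_{t\le T}\|(\tilde a-a)*\rho_t\|_\infty ,
\]
which vanishes for the physical system.

\begin{thm}\label{thm:main}
Assume (AK), (AI) and (AS). Let $0<\varepsilon<1$ and $0<\kappa<1/20$. There are constants $c,C>0$, depending only on $L,T,\varepsilon,\kappa$, with the following property. Suppose that $\sigma\ge N^{-\kappa}$ and $\dd\le c$. Then, with probability at least $1-CN^{-c}$, the solution of \eqref{eq:par} exists on $[0,T]$, no two particles come closer than $N^{-1-\varepsilon}$, and
\begin{equation}\label{eq:main}
\frac1N\sum_{i=1}^N\sup_{t\le T}|Z^i_t-\bar Z^i_t|\le C\bigl(N^{-1/2}+\dd\bigr)^{1-\varepsilon}.
\end{equation}
\end{thm}

Suppose that $\dd\to0$ as $N\to\infty$. By exchangeability, any fixed number of particles then converges in law to independent copies of $\bar Z$. By the law of large numbers on path space,
\begin{equation}\label{eq:emp}
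\sup_{t\le T}\mathcal W_1\Bigl(\frac1N\sum_{i=1}^N\delta_{Z^i_t},f_t\Bigr)\longrightarrow0\quad\text{in probability},
\end{equation}
where $\mathcal W_1$ is the Wasserstein distance.

\begin{rem}
The exponent $1/2$ is optimal. Let $\tilde a=a$ and $\sigma=\sigma_0$. The forces in \eqref{eq:par} sum to zero, so
\[
\frac1N\sum_i(\bar V^i_t-V^i_t)=\frac1N\sum_i\int_0^te^{-\beta(t-s)}a*\rho_s(\bar X^i_s)\,ds .
\]
The summands on the right are independent, bounded and centred. Unless they vanish, the average is of exact order $N^{-1/2}$ by the central limit theorem.
\end{rem}

\paragraph{Discussion}
The main difficulty is to show that close encounters are about as rare as they are for independent particles. Comparison with the $\bar Z^i$ cannot show this, because it says nothing at distances below $N^{-1/2}$.

We argue differently. A few particles moving in a \emph{prescribed} field have a bounded density in phase space, by Liouville's theorem, however rough the field is. The field of the other particles is not prescribed, since they react to the chosen ones. We remove this reaction by changing the drift of their Brownian motions. For the force exerted at distances larger than $r$, the cost in Girsanov's theorem is typically
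\[
\frac1{\sigma^2N}\int_{|x|>r}|x|^{-4}\,dx\asymp\frac1{\sigma^2Nr}.
\]
For fixed $\sigma$ this is small when $r\gg N^{-1}$. The force at distances below $r$ is kept exactly. A particle has about $Nr^2$ encounters at this distance, so for $r\ll N^{-1/2}$ they tie the particles into clusters of bounded size. Both conditions hold for $r$ slightly smaller than $N^{-1/2}$.

Several ingredients come from earlier work. Girsanov transforms that involve only finitely many particles were used by Jabir, Talay and Toma\v sevi\'c \cite{JTT}. Expansions in collision clusters belong to the theory of dilute gases \cite{Lanford,BGSS}. Averaging the force in time over an encounter is an idea of \cite{HJ}, and the multiplier in \eqref{eq:virial} below is of the type used in \cite{LiPe}. The Gronwall argument with different weights on positions and velocities is taken from \cite{LP}. Our contribution is to combine the first two ingredients under one stopping time, and to prove the encounter estimates that show this time is not reached.

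\subsection{Density estimation}

On the torus, let $\hat\rho_t(x)=(2\pi)^{-3}\sum_{|k|\le M}\gamma^N_k(t)e^{\mathrm{i}k\cdot x}$ with $M\ge1$. Replacing $X^j$ by $\bar X^j$ changes $\gamma_k^N$ by at most $|k|$ times the left side of \eqref{eq:main}. The resulting average has mean $\gamma_k$ and variance at most $1/N$. Parseval's identity and Markov's inequality therefore give, for each $t$ and with probability at least $1-CN^{-c}$,
\[
\|\hat\rho_t-\rho_t\|_{L_2}\le CM^{5/2}\bigl(N^{-1/2}+\dd\bigr)^{1-\varepsilon}+\Bigl(\sum_{|k|>M}|\gamma_k(t)|^2\Bigr)^{1/2}.
\]

\section{Specific models}\label{sec:models}

\subsection{Point charges and point masses in a heat bath}

Let the force be \eqref{eq:coulomb}, with either sign, and let $\sigma_0>0$. Bouchut \cite{Bouchut} proved the following. If $f_0\in L_1\cap L_\infty$ has a finite velocity moment of some order greater than $6$, then \eqref{eq:vpfp} has a global solution in $C([0,\infty);L_1)$ whose field $a*\rho$ is bounded on $[0,T]\times\R^3$ for every $T$. Under (AI) this implies (AS); see Section~\ref{app:field}. Theorem~\ref{thm:main} with $\dd=0$ gives the next result.

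\begin{thm}
Let $\tilde a=a$ be the force \eqref{eq:coulomb}, let $\sigma=\sigma_0>0$, and assume (AI). For every $T>0$ and $\varepsilon>0$ there are $c,C>0$ such that, with probability at least $1-CN^{-c}$, the system \eqref{eq:par} exists on $[0,T]$ and
\[
\frac1N\sum_{i=1}^N\sup_{t\le T}|Z^i_t-\bar Z^i_t|\le CN^{-1/2+\varepsilon}.
\]
In particular, \eqref{eq:emp} holds for the solution $f$ of \eqref{eq:vpfp}.
\end{thm}

\subsection{The Vlasov--Poisson equation}

Let $\beta=\sigma_0=0$ and $f_0\in C^1_c(\R^6)$. For either sign in \eqref{eq:coulomb}, equation \eqref{eq:vpfp} has a global classical solution whose support is bounded on bounded time intervals \cite{Pfaff,Schaeffer}. Thus (AS) holds for every $T$. The $\bar Z^i$ are now the characteristics of this solution, and $\dd=\sigma$.

\begin{thm}
In this setting let $\tilde a=a$, and let $\sigma=\sigma_N\to0$ with $\sigma_N\ge N^{-\kappa}$ for some $\kappa<1/20$. For every $T>0$ and $\varepsilon\in(0,1)$, the left side of \eqref{eq:main} is at most $C\sigma_N^{1-\varepsilon}$ with probability tending to one. In particular, \eqref{eq:emp} holds for the solution $f$ of the Vlasov--Poisson equation.
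\end{thm}

\subsection{Periodic systems and their projections}

\begin{lem}\label{lem:proj}
Let $\D=\T^3$ and let $U$ satisfy the conditions in (AK). Then (AK) holds for $\tilde a=a_K$, with a constant independent of $K\ge2$, and
\[
\|(a_K-a)*\rho_t\|_\infty\le\min\Bigl\{\sum_{|k|>K/2}|\hat a_k||\gamma_k(t)|,\ C\|\rho_t\|_\infty\frac{\log K}K\Bigr\}.
\]
\end{lem}

The proof is in Section~\ref{app:proj}. Assume (AI) and (AS), and let $\sigma=\sigma_0>0$. There is then a constant $K_0$ such that, for every $K\in[K_0,\infty]$, the error \eqref{eq:main} of the projected system \eqref{eq:proj} is at most
\[
C\Bigl(N^{-1/2}+\sup_{t\le T}\sum_{|k|>K/2}|\hat a_k||\gamma_k(t)|\Bigr)^{1-\varepsilon}
\]
with probability at least $1-CN^{-c}$. This is the counterpart of \cite[Theorem~1]{BS} for inverse square forces. No relation between $K$ and $N$ is needed. If the $\gamma_k$ decay exponentially, then $K$ of order $\log N$ already gives the rate $N^{-1/2+\varepsilon}$.

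\section{Proofs}\label{sec:proofs}

This section proves Theorem~\ref{thm:main}. The constants $c,C$ depend only on $L,T,\varepsilon,\kappa$. We may assume that $N$ exceeds such a constant and that $\dd\le1/4$. We write $X^{ij}=X^i-X^j$ and $V^{ij}=V^i-V^j$, and likewise with bars. Sums over pairs exclude $i=j$.

\subsection{Clusters and a stopping time}

Put
\begin{gather*}
\delta=\min\Bigl\{\frac\varepsilon{60},\frac{1/10-2\kappa}{26}\Bigr\},\qquad
r=N^{-1/2-7\delta},\qquad r_0=N^{-1-\delta},\qquad R=N^\delta,\\
h=r/R,\qquad q=r^2R^4=N^{-1-10\delta},\qquad k_0=\lceil1/\delta\rceil,\qquad\Lambda=(\log N)^2 .
\end{gather*}
A statement holds \emph{with high probability} (w.h.p.) if it fails with probability at most $CN^{-\delta/3}$.

Split the force as
\[
\Un=\chi(\cdot/r)\,\tilde U,\qquad\an=-\nabla\Un,\qquad\af=\tilde a-\an .
\]
Both parts are odd and bounded by $L_1|x|^{-2}$, where $L_1$ depends only on $L$. The near force vanishes for $|x|\ge r$, and the far force vanishes for $|x|\le r/2$. Put $B=2+TL_1(4\pi L+1)$.

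The multiples of $h$ in $[0,T]$ are called \emph{grid times}. Two particles are \emph{linked} at a given time if their distance is at most $3r$. Let $\tau$ be the minimum of $T$ and the first time $t$ at which one of the following holds.
\begin{description}
\item[(S1)] $|X^{ij}_t|\le r_0$ for some $i\ne j$.
\item[(S2)] $|V^i_t|\ge R$ for some $i$.
\item[(S3)] $N^{-1}\sum_j\int_0^t|\af(X^{ij}_s)|\,ds\ge B$ for some $i$.
\item[(S4)] $N^{-2}\sum_j\int_0^t|\af(X^{ij}_s)|^2\,ds\ge N^{-1/10+25\delta}$ for some $i$.
\item[(S5)] The graph of all links at grid times $\le t$ has a component with more than $k_0$ particles.
\end{description}
This is a stopping time, and the solution exists on $[0,\tau]$ because of (S1). If $\tau<T$, one of the five conditions holds at time $\tau$.

A \emph{cluster} is a component of the graph of all links at grid times strictly before $\tau$. Let $\mathcal C_i$ be the cluster of particle $i$. Every cluster has at most $k_0$ particles.

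If $\tau>0$, then on $[0,\tau]$ all speeds are at most $R$ and all distances are at least $r_0$. Moreover, particles in different clusters stay at a distance greater than $3r-2Rh=r$. So \emph{the near force acts only within clusters}.

\subsection{Small systems in a prescribed field}

In this subsection we fix continuous paths $w^i$ and a field $e(t,x)$ that is bounded and continuous together with its gradient in $x$. For a set $I$ of at most $2k_0$ indices, consider the system
\begin{equation}\tag{$\Sigma_I$}
dx^i=v^i\,dt,\qquad
dv^i=\Bigl(e(t,x^i)+\frac1N\sum_{j\in I\setminus\{i\}}\an(x^i-x^j)-\beta v^i\Bigr)dt+\sigma\,dw^i_t,\qquad i\in I.
\end{equation}
In the variables $(x^i,v^i-\sigma w^i)$ this is an ordinary differential equation with constant divergence $-3\beta|I|$. Away from collisions it can be solved uniquely in both directions of time. The flow between two times is injective on its domain, and it changes volume by a factor between $1/C$ and $C$. Here and below the constants do not depend on $e$ or $w$.

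We first consider a single particle whose initial state has density $f_0$. If $\int_0^t|e(s,x(s))|\,ds\le B$, then
\[
|v(0)|\ge|v(t)-\zeta_t|-B,\qquad\text{where }\zeta_t=\sigma\int_0^te^{-\beta(t-s)}dw_s .
\]
On this event $z(t)$ therefore has density at most $Ce^{-|v-\zeta_t|/L}$. Integration in $v$ gives
\begin{equation}\label{eq:one}
\E\Bigl[\phi(x(t));\ \int_0^t|e(s,x(s))|\,ds\le B\Bigr]\le C\|\phi\|_{L_1},\qquad\phi\ge0 .
\end{equation}

Now let $\mathcal T$ consist of the grid times and one more point of $[0,T]$. Let $t\in\mathcal T$ and $\emptyset\ne J\subset I$. Define $\mathcal S_t(I,J)$ as the set of states $z^I$ at time $t$ for which there is an interval $\mathcal J\ni t$, with endpoints in $\mathcal T$, such that
\begin{itemize}
\item the solution of $(\Sigma_I)$ exists on $\mathcal J$, and its speeds are at most $R$ there;
\item every particle of $I$ is joined to $J$ by a chain of links at times in $\mathcal T\cap\mathcal J$.
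\end{itemize}
The interval may be a single point. In later subsections, the extra point of $\mathcal T$ is always $t$ itself.

\begin{lem}\label{lem:vol}
For every fixed $z^J$, the set of $z^{I\setminus J}$ such that $z^I\in\mathcal S_t(I,J)$ has Lebesgue measure at most $Cq^{|I\setminus J|}$.
\end{lem}

\begin{proof}
We use induction on $|I|$, simultaneously for all $t\in\mathcal T$. The case $I=J$ is trivial.

Let $I\ne J$. Take $z^I\in\mathcal S_t(I,J)$ and a minimal interval $\mathcal J$ as in the definition. Let $u$ be an endpoint of $\mathcal J$, different from $t$ unless $\mathcal J=\{t\}$. Consider the graph of links at the times in $\mathcal T\cap\mathcal J\setminus\{u\}$, with the vertices of $J$ glued together. By minimality it has at least two components, and the links at time $u$ connect them. Choose a spanning tree of these components, and a leaf $I_2$ of the tree that does not contain $J$. Put $I_1=I\setminus I_2$.

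If $\mathcal J\ne\{t\}$, every point of $\mathcal J$ is within $h$ of a time at which $I_1$ and $I_2$ are not linked. Their distance thus exceeds $r$ on $\mathcal J$. In either case the two groups solve $(\Sigma_{I_1})$ and $(\Sigma_{I_2})$ on $\mathcal J$. Consequently, for some $i\in I_1$ and $j\in I_2$,
\begin{gather*}
z^{I_1}(t)\in\mathcal S_t(I_1,J),\qquad z^{I_2}(u)\in\mathcal S_u(I_2,\{j\}),\\
|x^j(u)-x^i(u)|\le3r,\qquad|v^j(u)|\le R .
\end{gather*}

Fix $I_2,u,i,j$ and $z^{I_1}(t)$. This determines $x^i(u)$. By induction, the possible values of $z^{I_2}(u)$ have measure at most $Cr^3R^3q^{|I_2|-1}$. The same bound holds for $z^{I_2}(t)$, by the volume bound for the flow of $(\Sigma_{I_2})$.

Integrate over $z^{I_1\setminus J}(t)$, using the induction hypothesis again. This gives $Cr^3R^3q^{|I\setminus J|-1}$. There are at most $CR/r$ choices of $(I_2,u,i,j)$, and $r^3R^3\cdot R/r=q$.
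\end{proof}

\subsection{Removing the influence of a few particles}

\begin{lem}\label{lem:girs}
Let $I\subset\{1,\dots,N\}$ be a deterministic set with $|I|\le\Lambda$. There are a probability measure $\PP^I$, processes $\tilde W^j$, and a random field $e$ of the kind considered above, with the following properties.
\begin{enumerate}
\item[(a)] $\E\Psi\le2\E^I\Psi+\exp(-N^{\delta/2})$ for every random variable $0\le\Psi\le1$.
\item[(b)] Under $\PP^I$ the states $Z^i_0$, $i\in I$, are independent with density $f_0$, and they are independent of $(e,\tilde W)$.
\item[(c)] Suppose that $I$ is a union of clusters. Then every union of clusters $I'\subset I$ solves $(\Sigma_{I'})$ on $[0,\tau]$, with the field $e$ and $w^i=\tilde W^i$. Moreover, $\int_0^\tau|e(t,X^i_t)|\,dt\le B$ for $i\in I$.
\end{enumerate}
\end{lem}

\begin{proof}
For all $j=1,\dots,N$, put
\[
\theta^j_t=\frac{\one_{\{t<\tau\}}}{\sigma N}\sum_{i\in I\setminus\{j\}}\af(X^{ji}_t),\qquad
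\tilde W^j_t=W^j_t+\int_0^t\theta^j_s\,ds .
\]
Let $M=\sum_j\int\theta^j\cdot dW^j$. The Cauchy--Schwarz inequality, (S4) and the choice of $\delta$ give
\[
\langle M\rangle_T\le\sigma^{-2}|I|^2N^{-1/10+25\delta}\le\Lambda^2N^{-\delta}.
\]
Define $d\PP^I/d\PP=\exp(-M_T-\frac12\langle M\rangle_T)$. This density is at least $1/2$ unless $M_T>1/2$. By the exponential martingale inequality,
\[
\PP(M_T>1/2)\le\exp\bigl(-N^\delta/(8\Lambda^2)\bigr).
\]
This proves (a). By Girsanov's theorem, $(Z^j_0,\tilde W^j)_{j\le N}$ has under $\PP^I$ the same law as $(Z^j_0,W^j)_{j\le N}$ has under $\PP$.

Let $(\hat X^j,\hat V^j)_{j\notin I}$ solve \eqref{eq:par} with the particles of $I$ deleted and the factor $1/N$ kept. Its initial states are $Z^j_0$ and its driving paths are $\tilde W^j$. Freeze this solution as soon as two of its particles are within $r_0/2$. Put
\[
e(t,x)=\frac1N\sum_{j\notin I}\af(x-\hat X^j_t).
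\]
This field is a measurable function of $(Z^j_0,\tilde W^j)_{j\notin I}$, which proves (b).

Finally, rewrite \eqref{eq:par} on $[0,\tau]$ in terms of $\tilde W$. All far forces exerted by particles of $I$ disappear. If $I$ is a union of clusters, there is also no near force between $I$ and its complement. By uniqueness for ordinary differential equations, $X^j=\hat X^j$ on $[0,\tau]$ for $j\notin I$. A particle of $I$ then feels only $e$ and the near forces of its own cluster. The bound on $e$ follows from (S3).
\end{proof}

Lemmas~\ref{lem:vol} and~\ref{lem:girs} give three estimates for the true particle system.

\begin{lem}\label{lem:three}
\begin{enumerate}
\item[(i)] The probability that $\max_i|V^i_0|\le R$ and (S5) holds at time $\tau$ is at most $CN^{-9}$.
\item[(ii)] Let $i\ne j$, $t\le T$ and $m\ge0$. For every measurable function $0\le\varphi\le N^{10}$,
\[
\E\bigl[\varphi(Z^i_t,Z^j_t);\ t<\tau,\ |\mathcal C_i\cup\mathcal C_j|=2+m\bigr]\le CN^{-10\delta m}\|\varphi\|_{L_1}+N^{-10}.
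\]
\item[(iii)] Fix $i$, an interval $\mathcal J\subset[0,T]$ and a measurable function $\phi\ge0$ on $\D$. With probability at least $1-CN^{-10}$,
\[
\sum_{j\ne i}\min\Bigl\{1,\int_{\mathcal J\cap[0,\tau]}\phi(X^{ij}_t)\,dt\Bigr\}\le CN|\mathcal J|\,\|\phi\|_{L_1}+C\log N .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) Starting from one cluster of the large component, add linked clusters one at a time. We obtain a union of clusters $I$ with $k_0<|I|\le2k_0$ that is connected by links at grid times $\le\tau$. By Lemma~\ref{lem:girs}(c), $Z^I_0\in\mathcal S_0(I,\{\min I\})$.

For fixed $I$, the last event has $\PP^I$-probability at most $Cq^{|I|-1}$, by Lemmas~\ref{lem:vol} and~\ref{lem:girs}(b). Apply Lemma~\ref{lem:girs}(a) and sum over $I$. The result is at most $CN(Nq)^{k_0}+N^{-10}\le CN^{-9}$.

(ii) Fix $I\supset\{i,j\}$ with $|I|=2+m\le2k_0$. On the event $\{t<\tau,\ \mathcal C_i\cup\mathcal C_j=I\}$, the state $Z^I_t$ is the image of $Z^I_0$ under the flow of $(\Sigma_I)$, and it belongs to $\mathcal S_t(I,\{i,j\})$. Under $\PP^I$, given $(e,\tilde W)$, this image has density at most $C$.

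By Lemma~\ref{lem:vol}, the $\PP^I$-expectation of $\varphi$ on the event is at most $Cq^m\|\varphi\|_{L_1}$. Apply Lemma~\ref{lem:girs}(a) to $N^{-10}\varphi$, and sum over the at most $N^m$ sets $I$.

(iii) Denote the summands by $\psi_j$. For a set $I$ with $i\notin I$ and $|I|\le k_0$, put $\Psi_I=k_0^{-1}\sum_{j\in I}\psi_j\le1$. Let $S$ be the sum of $\Psi_I$ over all clusters other than $\mathcal C_i$. Then $\sum_j\psi_j\le k_0(S+1)$.

Let $m=\lceil\log N\rceil$. Since each term of $S$ is at most $1$,
\begin{equation}\label{eq:fact}
(S-m)_+^m\le\sum_{I_0,\dots,I_m}\one\{I_0,\dots,I_m\text{ are clusters}\}\prod_{l=1}^m\Psi_{I_l}.
\end{equation}
The sum runs over ordered families of disjoint sets of size at most $k_0$ with $i\in I_0$.

Fix such a family, and use Lemma~\ref{lem:girs} for its union $I$. Let $z^{I_l}$ be the solution of $(\Sigma_{I_l})$ that starts from $Z_0^{I_l}$. By part (c) of that lemma, the corresponding term of \eqref{eq:fact} is at most
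\[
\one\bigl\{Z_0^{I_0}\in\mathcal S_0(I_0,\{i\})\bigr\}
\prod_{l=1}^m\ \sum_{j\in I_l}\int_{\mathcal J}\phi\bigl(x^i(t)-x^j(t)\bigr)\one_{G_j(t)}\,dt .
\]
An integrand is zero when a solution in it does not exist at time $t$. The event $G_j(t)$ is
\[
\begin{array}{ll}
\bigl\{\int_0^t|e(s,x^j(s))|\,ds\le B\bigr\}&\text{if }I_l=\{j\},\\[3pt]
\bigl\{z^{I_l}(t)\in\mathcal S_t(I_l,\{j\})\bigr\}&\text{if }|I_l|\ge2.
\end{array}
\]

Under $\PP^I$, given $(e,\tilde W,Z_0^{I_0})$, the $m$ factors are independent. A factor with $|I_l|=1$ has mean at most $C|\mathcal J|\|\phi\|_{L_1}$, by \eqref{eq:one}. A factor with $|I_l|=k\ge2$ has mean at most $CR^3q^{k-1}|\mathcal J|\|\phi\|_{L_1}$, by Lemma~\ref{lem:vol}; the factor $R^3$ comes from integration in $v^j$. The first indicator has mean at most $Cq^{|I_0|-1}$.

We now sum over the families, of which there are at most $\exp(C\log^2N)$. Since $NqR^3\le1$, Lemma~\ref{lem:girs}(a) gives
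\[
\E(S-m)_+^m\le C\bigl(CN|\mathcal J|\,\|\phi\|_{L_1}\bigr)^m+1 .
\]
Markov's inequality at the level $e^{10}(CN|\mathcal J|\|\phi\|_{L_1}+1)$ completes the proof.
\end{proof}

\subsection{Duration of encounters}

To use Lemma~\ref{lem:three}(iii) we must bound the contribution of a single pair. Call $b$ \emph{dyadic} if $b\in\{1,\frac12,\frac14,\dots\}$ and $b\ge r_0$. For such $b$, the function $g_b(x)=\chi(x/2)\sqrt{b^2+|x|^2}$ satisfies
\begin{equation}\label{eq:gb}
|\nabla g_b|\le C,\qquad\nabla^2g_b\ge\bigl(cb^{-1}\one_{\{|x|\le b\}}-C\bigr)\mathrm{Id}.
\end{equation}
Let $\Omega_0$ be the event that the following bounds hold for all $i\ne j$ and all dyadic $b$:
\begin{itemize}
\item $|Z^i_0|\le\Lambda$ and $\sup_{t\le T}|W^i_t|\le\Lambda$;
\item $|\int_0^tV^i\cdot dW^i|\le\Lambda+\int_0^t|V^i|^2ds$ for all $t\le\tau$;
\item $|\int_0^\tau\nabla g_b(X^{ij})\cdot d(W^i-W^j)|\le\Lambda$, and the same with $\bar X^{ij}$ and $T$ in place of $X^{ij}$ and $\tau$.
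\end{itemize}
By (AI) and the exponential martingale inequality, $\PP(\Omega_0^c)\le N^{-10}$. On $\Omega_0$ we have $|Z^i_t|\le CR$ for $t\le\tau$, and $|\bar Z^i_t|\le C\Lambda$ for $t\le T$.

Put $\omega_{ij}=|V^{ij}|+1/N$. We call a pair \emph{slow} at time $t$ if
\[
|X^{ij}_t|\le1\quad\text{and}\quad|X^{ij}_t|\,\omega_{ij}(t)\le N^{-1/2+5\delta}.
\]
Divide $[0,T]$ into consecutive intervals $\mathcal J_n=[t_{n-1},t_n]$ of length $\Delta=T/\lceil\log N\rceil$.

\begin{lem}\label{lem:enc}
With high probability, for all $i\ne j$, all $n$ and all $b\in(0,1]$,
\begin{align}
\int_0^\tau|X^{ij}|^{-9/5}\,dt&\le N^{4/5+9\delta},\label{eq:pair}\\
\frac1{N^2}\sum_{i,j}\int_0^\tau|X^{ij}|^{-2}\one\{(i,j)\text{ slow}\}\,dt&\le CN^{-1/2+15\delta},\label{eq:slow}\\
\frac1N\sum_j\int_{\mathcal J_n\cap[0,\tau]}\one\{|X^{ij}|\le b,\ (i,j)\text{ not slow}\}\,dt&\le C\Delta b^3 .\label{eq:fast}
\end{align}
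The bounds \eqref{eq:slow} and \eqref{eq:fast} also hold w.h.p.\ for the processes $\bar Z^i$, with $T$ in place of $\tau$.
\end{lem}

\begin{proof}
Write $\one_{ij}=\one\{r_0\le|X^{ij}|\le1\}$, and define
\[
P=\max_{i\ne j}\int_0^\tau\frac{\omega_{ij}^2}{|X^{ij}|}\one_{ij}\,dt,\qquad
Y=\sum_{i,j}\int_0^\tau\frac{\one_{ij}}{|X^{ij}|^3\omega_{ij}^3}\,dt .
\]
The integrand of $Y$, restricted to states of norm at most $CR$, has $L_1$-norm at most $CR^6\log^2N$. By Lemma~\ref{lem:three}(ii), $\E[Y;\Omega_0]\le CN^{2+6\delta}\log^2N$. Hence w.h.p.
\begin{equation}\label{eq:Y}
Y\le N^{2+8\delta}.
\end{equation}
We work on $\Omega_0$ and assume \eqref{eq:Y}. H\"older's inequality gives
\begin{equation}\label{eq:holder}
\int_0^\tau|X^{ij}|^{-9/5}\one_{ij}\,dt\le P^{3/5}Y^{2/5}\le P^{3/5}N^{(4+16\delta)/5}.
\end{equation}

Let $F^i=N^{-1}\sum_j\tilde a(X^{ij})$. At most $k_0$ particles exert a near force on particle $i$. By (S3) and \eqref{eq:holder},
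\begin{equation}\label{eq:force}
\int_0^\tau|F^i|\,dt\le B+\frac CN\,r_0^{-1/5}P^{3/5}N^{(4+16\delta)/5}=B+CN^{17\delta/5}P^{3/5}.
\end{equation}
Since $X^{ij}$ is differentiable in time,
\begin{equation}\label{eq:virial}
d\bigl(\nabla g_b(X^{ij})\cdot V^{ij}\bigr)=V^{ij}\cdot\nabla^2g_b(X^{ij})V^{ij}\,dt+\nabla g_b(X^{ij})\cdot dV^{ij}.
\end{equation}
Integrating and using \eqref{eq:gb}, we find
\[
\frac1b\int_0^\tau|V^{ij}|^2\one_{\{|X^{ij}|\le b\}}\,dt\le CR^2+C\int_0^\tau(|F^i|+|F^j|)\,dt .
\]
Sum over dyadic $b$, and note that $N^{-2}/r_0\le1$. With \eqref{eq:force} this yields
\[
P\le C\log N\,\bigl(N^{2\delta}+N^{17\delta/5}P^{3/5}\bigr).
\]
As $P$ is finite, it follows that
\begin{equation}\label{eq:P}
P\le N^{9\delta}.
\end{equation}
Now \eqref{eq:pair} follows from \eqref{eq:holder}.

For a slow pair we have
\[
|X^{ij}|^{-2}=\frac{(|X^{ij}|\omega_{ij})\,\omega_{ij}^2}{|X^{ij}|^3\omega_{ij}^3}\le\frac{CN^{-1/2+7\delta}}{|X^{ij}|^3\omega_{ij}^3}.
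\]
So \eqref{eq:slow} follows from \eqref{eq:Y}.

If a pair is not slow and $|X^{ij}|\le b\le1$, then $\omega_{ij}^2/|X^{ij}|\ge N^{-1+10\delta}b^{-3}$. By \eqref{eq:P}, each integral in \eqref{eq:fast} is therefore at most $N^{1-\delta}b^3$. Apply Lemma~\ref{lem:three}(iii) with $\phi=\one_{\{|x|\le b\}}/(N^{1-\delta}b^3)$, for all $i$, all $n$ and all dyadic $b$. It bounds the left side of \eqref{eq:fast} by
\[
C\Delta b^3+CN^{-\delta}b^3\log N\le C\Delta b^3 .
\]
Other values $b\ge r_0$ are rounded up to dyadic ones. For $b<r_0$ the left side vanishes.

We turn to the independent processes $\bar Z^i$. On $\Omega_0$, a pair that comes within $r_0$ spends time at least $cr_0/\Lambda$ within $2r_0$. By (AS), the expected total time that all pairs spend within $2r_0$ is at most $CN^2r_0^3$. So all distances exceed $r_0$, except with probability $C\Lambda N^{-2\delta}$.

Define $\bar P$ and $\bar Y$ as above, with bars and with $T$ in place of $\tau$. The bound \eqref{eq:Y} holds for $\bar Y$ because $f_t$ is bounded. The force $a*\rho_t$ is bounded, so \eqref{eq:virial} gives
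\begin{equation}\label{eq:Pbar}
\bar P\le C\Lambda^2\log N\le N^\delta\quad\text{on }\Omega_0 .
\end{equation}
Given $\bar Z^i$, the summands in Lemma~\ref{lem:three}(iii) are now independent, with means at most $L|\mathcal J|\|\phi\|_{L_1}$. Their sum obeys the stated bound by Chernoff's inequality. The proofs of \eqref{eq:slow} and \eqref{eq:fast} then apply unchanged.
\end{proof}

\subsection{Comparison with the mean-field trajectories}

\begin{lem}\label{lem:fluct}
Let
\[
\mathcal R^i_t=\int_0^t\Bigl(\frac1N\sum_j\tilde a(\bar X^{ij}_s)-\tilde a*\rho_s(\bar X^i_s)\Bigr)ds .
\]
With high probability, $N^{-1}\sum_i\sup_{t\le T}|\mathcal R^i_t|\le N^{-1/2+2\delta}$.
\end{lem}

\begin{proof}
Fix $i$. The missing term $j=i$ and the part of $\tilde a$ on $\{|x|<r_0\}$ contribute at most $C/N$ to $\E\sup_t|\mathcal R^i_t|$. Put
\[
\xi_j(t)=\int_0^t\tilde a(\bar X^{ij})\one_{\{|\bar X^{ij}|\ge r_0\}}\,ds,
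\]
and let $\xi_j^*\le Cr_0^{-2}$ be the total variation of $\xi_j$ on $[0,T]$. By the Cauchy--Schwarz inequality,
\[
(\xi_j^*)^2\le C+C\bar P\int_0^T\frac{\one\{r_0\le|\bar X^{ij}|\le1\}}{|\bar X^{ij}|^3|\bar V^{ij}|^2}\,dt .
\]
We have $\int f_t(x,v)|v-v'|^{-2}dv\le C$, since $f_t$ and $\rho_t$ are bounded. So the last integral has mean at most $C\log N$. By \eqref{eq:Pbar} and $\PP(\Omega_0^c)\le N^{-10}$, we get $\E(\xi_j^*)^2\le CN^\delta\log N$.

Given $\bar Z^i$, the processes $\xi_j$ are independent. Symmetrization with independent random signs $\epsilon_j$ gives
\[
\E\sup_t\Bigl|\sum_j\bigl(\xi_j(t)-\E[\xi_j(t)\,|\,\bar Z^i]\bigr)\Bigr|\le2\E\sup_t\Bigl|\sum_j\epsilon_j\xi_j(t)\Bigr| .
\]
Condition on all the $\xi_j$. Split $[0,T]$ into $N$ intervals, on each of which their variations sum to $N^{-1}\sum_j\xi_j^*$. Hoeffding's inequality at the endpoints shows that the conditional mean of the last supremum is at most $C\bigl(\log N\sum_j(\xi_j^*)^2\bigr)^{1/2}$.

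Hence $\E\sup_t|\mathcal R^i_t|\le CN^{-1/2+\delta/2}\log N$, and Markov's inequality proves the lemma.
\end{proof}

\begin{lem}\label{lem:comp}
With high probability,
\[
\frac1N\sum_i\sup_{t\le\tau}|Z^i_t-\bar Z^i_t|\le C(N^{-1/2}+\dd)^{1-\varepsilon}.
\]
\end{lem}

\begin{proof}
Put $\ell=N^{-1/2+15\delta}+\dd$ and $\Gamma=\sqrt{\log(1/\ell)}$, so that $1\le\Gamma\le\sqrt{\log N}$. By (AK),
\begin{equation}\label{eq:secant}
|\tilde a(x)-\tilde a(y)|\le C\min\bigl\{|x|^{-2},\ |x-y|\,|x|^{-3}\bigr\}\qquad\text{if }|x|\le|y|.
\end{equation}
Indeed, the second bound follows from the mean value theorem if $|x-y|\le|x|/2$, and from the first bound otherwise.

Define
\begin{align*}
\lambda_{ij}&=|X^{ij}|^{-3}\,\one\{|X^{ij}|>\ell\text{ and }(i,j)\text{ not slow}\},\\
s_{ij}&=|X^{ij}|^{-2}\,\one\{|X^{ij}|\le\ell\text{ or }(i,j)\text{ slow}\},
\end{align*}
and define $\bar\lambda_{ij}$ and $\bar s_{ij}$ in the same way from $\bar Z$. Apply \eqref{eq:secant} with $x$ the shorter of $X^{ij}$ and $\bar X^{ij}$. This gives
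\[
|\tilde a(X^{ij})-\tilde a(\bar X^{ij})|\le C\bigl(|X^i-\bar X^i|+|X^j-\bar X^j|\bigr)(\lambda_{ij}+\bar\lambda_{ij})+C(s_{ij}+\bar s_{ij}).
\]
Sum \eqref{eq:fast} over dyadic shells, use $\lambda_{ij}\le1$ for $|X^{ij}|\ge1$, and use \eqref{eq:slow}. We obtain, for all $i$ and $n$,
\[
\frac1N\sum_j\int_{\mathcal J_n\cap[0,\tau]}(\lambda_{ij}+\bar\lambda_{ij})\,dt\le C\Delta\Gamma^2,\qquad
\frac1{N^2}\sum_{i,j}\int_0^\tau(s_{ij}+\bar s_{ij})\,dt\le C\ell .
\]

Let $\mathsf x_n=N^{-1}\sum_i\sup_{t\le t_n\wedge\tau}|X^i_t-\bar X^i_t|$, and define $\mathsf v_n$ similarly from the velocities. We have
\begin{align*}
V^i_t-\bar V^i_t={}&\frac1N\sum_j\int_0^t\bigl(\tilde a(X^{ij})-\tilde a(\bar X^{ij})\bigr)ds-\beta\int_0^t(V^i-\bar V^i)\,ds\\
&+\mathcal R^i_t+\int_0^t(\tilde a-a)*\rho_s(\bar X^i)\,ds+(\sigma-\sigma_0)W^i_t .
\end{align*}
By Chebyshev's inequality, $N^{-1}\sum_i\sup_t|W^i_t|\le C$ w.h.p. Together with Lemma~\ref{lem:fluct}, this shows that the second line contributes at most $C\ell$ to $\mathsf v_n$. Since $\lambda_{ij}$ and $\bar\lambda_{ij}$ are symmetric in $i$ and $j$,
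\[
\mathsf v_n\le C\ell+C\Delta\sum_{l\le n}(\Gamma^2\mathsf x_l+\mathsf v_l),\qquad
\mathsf x_n\le\Delta\sum_{l\le n}\mathsf v_l .
\]

Thus $D_n=\Gamma\mathsf x_n+\mathsf v_n$ satisfies $D_n\le C\ell+C\Gamma\Delta\sum_{l\le n}D_l$. The term $l=n$ can be absorbed, because $\Gamma\Delta\le C/\sqrt{\log N}$. The discrete Gronwall lemma gives
\[
D_n\le C\ell e^{C\Gamma}\le C\ell^{1-\varepsilon/2}.
\]
Finally, $\ell\le2(N^{-1/2}+\dd)^{1-30\delta}$ and $30\delta\le\varepsilon/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

By Lemma~\ref{lem:comp}, it suffices to show that w.h.p.\ none of (S1)--(S5) holds at time $\tau$. We work on $\Omega_0$ and assume the conclusions of Lemmas~\ref{lem:enc} and~\ref{lem:comp}. We also assume that
\begin{equation}\label{eq:sep}
|X^{ij}_0|\ge N^{-3/4}\quad\text{for all }i\ne j,
\end{equation}
which fails with probability at most $CN^{-1/4}$. Condition (S5) is excluded by Lemma~\ref{lem:three}(i).

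\paragraph{Condition (S4)}
By \eqref{eq:pair}, each pair satisfies
\[
\int_0^\tau|\af(X^{ij})|^2dt\le m_2:=Cr^{-11/5}N^{4/5+9\delta}.
\]
Also $\|\af\|_{L_2}^2\le C/r$. Lemma~\ref{lem:three}(iii) with $\phi=|\af|^2/m_2$ gives, w.h.p.\ for all $i$,
\[
\frac1{N^2}\sum_j\int_0^\tau|\af(X^{ij})|^2dt\le\frac C{Nr}+\frac{Cm_2\log N}{N^2}\le CN^{-1/10+122\delta/5}\log N .
\]
This is smaller than $N^{-1/10+25\delta}$.

\paragraph{Condition (S3)}
Let $b_1\in(0,1)$ be a constant to be chosen, and put $g(x)=L_1\max\{|x|,b_1\}^{-2}$. Then $|\af|\le|\af|\one_{\{|x|\le b_1\}}+g$.

By \eqref{eq:pair}, each pair satisfies $\int_0^\tau|\af(X^{ij})|\,dt\le m_1:=Cr^{-1/5}N^{4/5+9\delta}$. Lemma~\ref{lem:three}(iii) gives, w.h.p.\ for all $i$,
\[
\frac1N\sum_j\int_0^\tau|\af(X^{ij})|\one_{\{|X^{ij}|\le b_1\}}dt\le Cb_1+\frac{Cm_1\log N}N .
\]
The constant $C$ does not depend on $b_1$, and the last term tends to zero. Fix $b_1$ so that the right side is at most $1$.

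The function $g$ is Lipschitz, and $g*\rho_t\le L_1(4\pi L+1)$. Let $\bar\rho^N_t$ be the empirical measure of the $\bar X^j_t$. Then
\[
\frac1N\sum_jg(X^{ij}_t)\le L_1(4\pi L+1)+C\mathcal W_1(\bar\rho^N_t,\rho_t)+\frac CN\sum_j|X^j_t-\bar X^j_t| .
\]
For laws on $\R^3$ with bounded second moments, $\E\mathcal W_1(\bar\rho^N_t,\rho_t)\le CN^{-1/3}$ \cite[Theorem~1]{FG}. The last term is controlled by Lemma~\ref{lem:comp}. If $\dd\le c$ with $c$ small enough, the integral of the right side over $[0,\tau]$ is therefore w.h.p.\ less than $B-1$. This excludes (S3).

\paragraph{Condition (S2)}
For a cluster $\mathcal C$, put
\[
\mathcal E_t=\frac12\sum_{i\in\mathcal C}|V^i_t|^2,\qquad
H_t=\mathcal E_t+\frac1N\sum_{i,j\in\mathcal C,\ i<j}\Un(X^{ij}_t).
\]
Apply It\^o's formula to each $|V^i|^2$ and sum over $\mathcal C$. The work of the near forces cancels the change of potential energy. By (S3), \eqref{eq:sep} and the definition of $\Omega_0$,
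\begin{equation}\label{eq:H}
|H_t|\le C\Lambda^2+C\sup_{s\le t}\mathcal E_s^{1/2}+C\int_0^t\mathcal E_s\,ds,\qquad t\le\tau .
\end{equation}
Moreover, $|H-\mathcal E|\le C/(Nr_0)=CN^\delta$. Young's inequality and Gronwall's lemma give $\mathcal E_t\le CN^\delta$. Hence
\begin{equation}\label{eq:speed}
|V^i_t|\le CN^{\delta/2}<R,\qquad t\le\tau,
\end{equation}
which excludes (S2).

By \eqref{eq:pair} we also have $\int_0^\tau|H-\mathcal E|\,dt\le C$. Inserting this and \eqref{eq:speed} in \eqref{eq:H}, and using Gronwall's lemma again, we get
\begin{equation}\label{eq:shell}
|H_t|\le CN^{\delta/2},\qquad t\le\tau .
\end{equation}

\paragraph{Condition (S1)}
Suppose that $|X^{ij}_\tau|\le r_0$. Then $i$ and $j$ lie in the same cluster. By \eqref{eq:sep} and \eqref{eq:speed}, the pair has spent time at least $cr_0N^{-\delta/2}$ at distance at most $2r_0$ before $\tau$. We bound the expectation of this time by Lemma~\ref{lem:three}(ii), sum over the pairs, and apply Markov's inequality. There are two cases.

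Suppose first that the cluster has at least three particles. During this time $(Z^i,Z^j)$ lies in a deterministic set of volume at most $Cr_0^3R^9$. Since $m\ge1$, this case has probability at most
\[
\frac{CN^2\cdot N^{-10\delta}r_0^3R^9}{r_0N^{-\delta/2}}=CN^{-5\delta/2}.
\]

Suppose now that the cluster is $\{i,j\}$. The near forces cancel in the equation for $V^i+V^j$. So $|V^i+V^j|\le C\Lambda$, and $|X^i|\le C\Lambda$ whenever $|X^{ij}|\le2r_0$. We have
\[
H=\tfrac14|V^i+V^j|^2+\tfrac14|V^{ij}|^2+N^{-1}\Un(X^{ij}).
\]
By \eqref{eq:shell}, $|V^{ij}|^2$ lies in an interval of length $CN^{\delta/2}$ determined by $X^{ij}$. Together with \eqref{eq:speed}, this confines $V^{ij}$ to a set of volume at most $CN^\delta$. Thus $(Z^i,Z^j)$ lies in a deterministic set of volume at most $C\Lambda^6r_0^3N^\delta$. This case has probability at most
\[
\frac{CN^2\cdot\Lambda^6r_0^3N^\delta}{r_0N^{-\delta/2}}=C\Lambda^6N^{-\delta/2}.
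\]

So w.h.p.\ $\tau=T$, and all distances exceed $r_0\ge N^{-1-\varepsilon}$ on $[0,T]$. Lemma~\ref{lem:comp} now gives \eqref{eq:main}.\ \rule{0.5em}{0.5em}

\section{Appendix}

\subsection{Proof of Lemma~\ref{lem:proj}}\label{app:proj}

We have $a_K=-\nabla(U*\eta_K)$, where $\eta_K(x)=(2\pi)^{-3}\sum_k\chi(k/K)e^{\mathrm{i}k\cdot x}$. By Poisson summation, $\eta_K$ is the periodization of $K^3\eta(K\,\cdot)$ for an even Schwartz function $\eta$ with integral one. Hence $\|\eta_K\|_{L_1}\le C$ and $|\nabla^n\eta_K(y)|\le C|y|^{-3-n}$ for $n\le2$.

Fix $x\ne0$, and write $U=U_1+U_2$ with $U_1(y)=\chi(2y/|x|)U(y)$. The function $U_1$ is supported in $\{|y|\le|x|/2\}$, and
\[
\|U_1\|_{L_1}\le C|x|^2,\qquad\|\nabla^nU_2\|_\infty\le C|x|^{-1-n}.
\]
Therefore
\[
|\nabla^n(U*\eta_K)(x)|\le|U_1*\nabla^n\eta_K(x)|+|(\nabla^nU_2)*\eta_K(x)|\le C|x|^{-1-n},
\]
which is (AK).

The first error bound is read off from the Fourier series. For the second, \eqref{eq:secant} gives $\|a(\cdot-y)-a\|_{L_1}\le C|y|\log(2+1/|y|)$. Integrating against $|\eta_K(y)|$, we get $\|a_K-a\|_{L_1}\le CK^{-1}\log K$.\ \rule{0.5em}{0.5em}

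\subsection{Bounded fields give bounded densities}\label{app:field}

Let $\sigma_0>0$, assume (AI), and let $f$ be the solution of \cite{Bouchut}, with bounded field $E=a*\rho$. Then $f$ is the unique solution of the linear kinetic Fokker--Planck equation with field $E$. It is the density of the weak solution of the linear stochastic equation, which Girsanov's theorem constructs from the equation without field.

Mollify $E$. For the mollified fields, the argument for \eqref{eq:one}, with $T\|E\|_\infty$ in place of $B$, bounds the spatial densities uniformly. These fields converge to $E$ boundedly and almost everywhere. So the Girsanov densities converge in $L_1$, and the bound passes to $\rho_t$.

The field $E$ is then log-Lipschitz, and the weak solution is a strong one. Thus (AS) holds after increasing $L$.

\begin{thebibliography}{99}

\bibitem{BS} D.~Belomestny and J.~Schoenmakers. Projected particle methods for solving McKean--Vlasov stochastic differential equations. \emph{SIAM J. Numer. Anal.}, 56:3169--3195, 2018. arXiv:1708.08087.

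\bibitem{BGSS} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond and S.~Simonella. Cluster expansion for a dilute hard sphere gas dynamics. \emph{J. Math. Phys.}, 63:073301, 2022.

\bibitem{Bouchut} F.~Bouchut. Existence and uniqueness of a global smooth solution for the Vlasov--Poisson--Fokker--Planck system in three dimensions. \emph{J. Funct. Anal.}, 111:239--258, 1993.

\bibitem{BoSa} A.~Bouillon and G.~Samaey. Convergence of a single-ensemble multilevel scheme for McKean--Vlasov SDEs. arXiv:2609.10000, 2026.

\bibitem{BDJ} D.~Bresch, M.~Duerinckx and P.-E.~Jabin. A duality method for mean-field limits with singular interactions. arXiv:2402.04695, 2024.

\bibitem{BJS} D.~Bresch, P.-E.~Jabin and J.~Soler. A new approach to the mean-field limit of Vlasov--Fokker--Planck equations. \emph{Anal. PDE}, 18:1037--1064, 2025.

\bibitem{CCS} J.~A.~Carrillo, Y.-P.~Choi and S.~Salem. Propagation of chaos for the Vlasov--Poisson--Fokker--Planck equation with a polynomial cut-off. \emph{Commun. Contemp. Math.}, 21:1850039, 2019.

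\bibitem{FHP} M.~Feistl-Held and P.~Pickl. On the mean-field limit for the Vlasov--Poisson system. Preprint, 2025.

\bibitem{FG} N.~Fournier and A.~Guillin. On the rate of convergence in Wasserstein distance of the empirical measure. \emph{Probab. Theory Related Fields}, 162:707--738, 2015.

\bibitem{HZZ} Z.~Hao, X.~Zhang and X.~Zhao. Quantitative propagation of chaos and fluctuations for kinetic McKean--Vlasov SDEs with singular interaction kernels. arXiv:2607.13379, 2026.

\bibitem{HJ} M.~Hauray and P.-E.~Jabin. Particle approximation of Vlasov equations with singular forces: propagation of chaos. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 48:891--940, 2015.

\bibitem{HS} M.~Hauray and S.~Salem. Propagation of chaos for the Vlasov--Poisson--Fokker--Planck system in 1D. \emph{Kinet. Relat. Models}, 12:269--302, 2019.

\bibitem{HLP} H.~Huang, J.-G.~Liu and P.~Pickl. On the mean-field limit for the Vlasov--Poisson--Fokker--Planck system. \emph{J. Stat. Phys.}, 181:1915--1965, 2020.

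\bibitem{HKN} M.~Hutzenthaler, T.~Kruse and T.~A.~Nguyen. Multilevel Picard approximations for McKean--Vlasov stochastic differential equations. arXiv:2103.10870, 2021.

\bibitem{JTT} J.-F.~Jabir, D.~Talay and M.~Toma\v sevi\'c. Mean-field limit of a particle approximation of the one-dimensional parabolic--parabolic Keller--Segel model without smoothing. \emph{Electron. Commun. Probab.}, 23, paper 84, 2018.

\bibitem{Lanford} O.~E.~Lanford. Time evolution of large classical systems. In \emph{Dynamical Systems, Theory and Applications}, Lecture Notes in Phys.~38, pages 1--111. Springer, 1975.

\bibitem{LP} D.~Lazarovici and P.~Pickl. A mean field limit for the Vlasov--Poisson system. \emph{Arch. Ration. Mech. Anal.}, 225:1201--1231, 2017.

\bibitem{LiPe} P.-L.~Lions and B.~Perthame. Lemmes de moments, de moyenne et de dispersion. \emph{C. R. Acad. Sci. Paris S\'er. I Math.}, 314:801--806, 1992.

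\bibitem{McKean} H.~P.~McKean. A class of Markov processes associated with nonlinear parabolic equations. \emph{Proc. Natl. Acad. Sci. USA}, 56:1907--1911, 1966.

\bibitem{Pfaff} K.~Pfaffelmoser. Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data. \emph{J. Differential Equations}, 95:281--303, 1992.

\bibitem{Schaeffer} J.~Schaeffer. Global existence of smooth solutions to the Vlasov--Poisson system in three dimensions. \emph{Comm. Partial Differential Equations}, 16:1313--1335, 1991.

\bibitem{Sznitman} A.-S.~Sznitman. Topics in propagation of chaos. In \emph{\'Ecole d'\'Et\'e de Probabilit\'es de Saint-Flour XIX}, pages 165--251. Springer, 1991.

\bibitem{STT} \L.~Szpruch, S.~Tan and A.~Tse. Iterative multilevel particle approximation for McKean--Vlasov SDEs. \emph{Ann. Appl. Probab.}, 29:2230--2265, 2019.

\end{thebibliography}

\end{document}
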